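\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amscd,amsmath}
\usepackage{mathptmx}

\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\qf}{\mathrm{qf}}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\wt}{\widetilde}
\newcommand{\Om}{\Omega_{\bb P^1}}
\newcommand{\Si}{\Sigma_{\bb P^1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmm}{Theorem}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

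\begin{document}

\title{Reconstructing finite $\bb P^1$-loop spaces from framed correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Motivic homotopy theory, framed correspondences, iterated loop spaces}
\subjclass[2020]{14F42; 55P35}

\begin{abstract}
We prove a motivic version of the May--Segal approximation theorem. Over an infinite perfect field of any characteristic, for every $n\geq1$ and every $\bb A^1$-connected pointed space $X$, the space $\Om^n\Si^nX$ is motivically equivalent to the space of Voevodsky's framed correspondences of level $n$ with labels in $X$. The $S^1$-stable version holds for all $X$. The proof descends from the Garkusha--Panin theorem, which is the case $n=\infty$, by means of transversality and cross effects.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

The approximation theorem of May~\cite{May} and Segal~\cite{Seg} says that, for a connected pointed space $X$, the space $\Omega^n\Sigma^nX$ is equivalent to the space of finite subsets of $\bb R^n$ with labels in $X$. It is the geometric basis of the theory of $n$-fold loop spaces. Its limit as $n\to\infty$ describes $\Omega^\infty\Sigma^\infty X$.

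In motivic homotopy theory one takes loops with respect to $\bb P^1$. In a letter of 2000, Voevodsky~\cite{Voe1} singled out the unstable theory of such loop spaces as ``the most interesting but also the most difficult case''. His substitute for configuration spaces is the sheaf $Fr_n(-,W)$ of framed correspondences of level $n$~\cite{Voe2}. A section over $U$ consists of a closed subset $Z\subset\bb A^n\times U$ finite over $U$, together with $n$ equations for $Z$ and a map to $W$, both defined on an \'etale neighbourhood of $Z$. There is a canonical map
$$Fr_n(-,W)\to\Om^n\Si^nW_+,$$
the algebraic form of Segal's scanning map.

Garkusha and Panin~\cite{GP} showed that, for connected simplicial schemes, this map becomes a motivic equivalence in the colimit over $n$. Their theory underlies the comparison of framed and Milnor--Witt motivic complexes in~\cite{Gar} and the recognition principle for infinite $\bb P^1$-loop spaces in~\cite{EHKSY}.

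Much less is known for finite $n$. Cazanave~\cite{Caz} described the connected components of $\Om\bb P^1$ by rational functions. Bachmann~\cite{Bac} identified the $\bb G_m$-loop spaces of split reductive groups with affine Grassmannians. Asok, Bachmann and Hopkins~\cite{ABH} proved a Freudenthal theorem, which controls $\Om\Si X$ in a range, and Bachmann and Hopkins~\cite{BH} computed the homology of certain $\bb P^1$-loop spaces at the characteristic. To our knowledge no geometric model of $\Om^n\Si^nX$ for general $X$ has appeared, even for $n=1$.

The main result of this paper is that Voevodsky's sheaves are such a model. In Section~\ref{sec:scan} we extend $Fr_n$ to a functor on all pointed spaces. On simplicial smooth schemes it is Voevodsky's functor, applied degreewise. We then prove the following (see Theorem~\ref{approx}).

\begin{thmm}[Approximation]
Let $k$ be an infinite perfect field and $n\geq1$. For every $\bb A^1$-connected pointed space $X$ the scanning map
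$$Fr_n(X)\to\Om^n\Si^nX$$
is a motivic equivalence.
\end{thmm}

For example, if $q>n$ then the $n$-fold $\bb P^1$-loop space of the sphere $T^q=\bb A^q/(\bb A^q-0)$ is the motivic localization of the sheaf of sets $\uHom((\bb P^1)^{\wedge n},T^q)$. No resolution of the source or the target is needed (Corollary~\ref{spheres}). For $S^1$-spectra the theorem holds with no connectivity assumption (Theorem~\ref{stable}).

As in topology, approximation leads to a recognition principle (see Theorem~\ref{recon}).

\begin{thmm}[Reconstruction]
The motivic localization of $Fr_n$ is a monad on connected pointed motivic spaces. The functor $\Om^n$ identifies the $\infty$-category of pointed motivic spaces generated under colimits by $S^1\wedge T^n\wedge W_+$, $W$ smooth, with the $\infty$-category of algebras over this monad.
\end{thmm}

The proof in~\cite{GP} rests on cancellation and on strict homotopy invariance of framed presheaves. Both use correspondences of unbounded level, so we descend from the result of~\cite{GP} instead of imitating its proof. We measure the failure of the $S^1$-stable theorem by a spectrum, the \emph{defect}. By~\cite{GP} the framed motive of $T^c\wedge W_+$ has no defect. By transversality, this framed motive is obtained from $T^c\wedge W_+$ by attaching Thom spaces of rank at least $2c$. It follows that the defect is more highly connected than itself, hence zero. A second induction of the same kind, with cross effects in place of Thom spaces, gives the unstable theorem.

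Several ingredients have well-known ancestors. Perturbing equations by high powers of the coordinates is in the spirit of Suslin's moving lemma~\cite{Sus} and its framed versions~\cite{GNP,Dru}. Estimating a stabilization map by the codimension of a stratum is the method of~\cite{Voe3,ABH}, where it is applied to symmetric powers. The use of cross effects comes from Goodwillie's calculus~\cite{Goo}.

From now on $k$ is an infinite perfect field, $Sm/k$ is the category of smooth separated $k$-schemes of finite type, and $n\geq1$ is fixed.

\section{Quasi-finite presheaves and the scanning map}\label{sec:scan}

A \emph{space} is a pointed simplicial presheaf on $Sm/k$. Homotopy fibres and homotopy colimits of spaces are taken in the Nisnevich local homotopy theory. We write $L$ for motivic fibrant replacement. Up to local equivalence, $LX$ is the colimit of the sequence obtained by applying alternately $\Sing$ and local fibrant replacement~\cite{MV}. A space is \emph{local} if $X\to LX$ is a local equivalence, and \emph{$\bb A^1$-connected} if $LX$ is connected.

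A space or an $S^1$-spectrum is \emph{$c$-connective} if its homotopy sheaves $\pi_i$ vanish for $i<c$. A map is \emph{$m$-connected} if its homotopy fibres are $m$-connective. We put $\bb P^{\wedge n}=(\bb P^1,\infty)^{\wedge n}$ and $\Om^nX=\uHom(\bb P^{\wedge n},LX)$, and we identify $\Si^nX$ with $T^n\wedge X$.

We use the following facts. See \cite[Ch.~5--6]{Mor}, \cite{Mor2} and \cite[\S2]{AWW} for (M1), (M2) and (M4), and \cite[3.15]{Hoy} for (M3).

\begin{itemize}
\item[(M1)] A connected space is local if and only if $\pi_1$ is strongly $\bb A^1$-invariant and the higher $\pi_i$ are strictly $\bb A^1$-invariant. A strongly $\bb A^1$-invariant abelian sheaf is strictly $\bb A^1$-invariant. Such sheaves are closed under kernels, cokernels and extensions.
\item[(M2)] For spaces and for $S^1$-spectra, $L$ preserves $c$-connectivity and $\Om^n$ lowers connectivity by at most $n$.
\item[(M3)] $L$ preserves finite products. If $Z$ and $Z'$ are local, then $L(X\times^h_ZZ')\simeq LX\times^h_ZZ'$.
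\item[(M4)] $L$ preserves a homotopy fibre sequence with connected base $B$ whenever $L\Omega B$ is connected.
\end{itemize}

Let $\cc C$ be the category of pairs $(U,Y)$ of objects of $Sm/k$ equipped with an \'etale map $Y\to\bb A^n\times U$. A morphism consists of a map $U'\to U$ and a compatible map $Y'\to Y$ over $\bb A^n$. The coordinates on $\bb A^n$ are $x_1,\dots,x_n$.

For a pointed simplicial presheaf $\cc A$ on $\cc C$ and $S\in Sm/k$, put $\cc A^S(U,Y)=\cc A(U\times S,Y\times S)$. This defines $\Sing\cc A$, and also $\bb A^1$-homotopies, which are maps $\cc A\to\cc B^{\bb A^1}$. The word \emph{stalkwise} refers to the Nisnevich stalks of $\cc A(U,-)$ on $\bb A^n\times U$, for all $U$. A space $A$ is regarded as a presheaf on $\cc C$ by $A(U,Y)=A(Y)$.

\begin{defs}
A pointed presheaf $\cc A$ on $\cc C$ is \emph{quasi-finite} if, Nisnevich locally on $Y$, every $s\in\cc A(U,Y)$ vanishes in the associated sheaf outside a closed subset which is quasi-finite over $U$.

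In this case $\pi_!\cc A(U)$ denotes the set of those global sections of the sheaf $\cc A(U,-)_{\mathrm{nis}}$ on $\bb A^n\times U$ which vanish outside a closed subset finite over $U$. Both notions apply degreewise to simplicial presheaves, and $\pi_!\cc A$ is then a space.
\end{defs}

If $\cc A$ is quasi-finite, then so is $\cc A\wedge\cc H$ for every $\cc H$. Homotopy colimits of quasi-finite presheaves are quasi-finite.

For $u\in U$ and a closed point $z\in\bb A^n_{k(u)}$, put $\cc A_z=\colim\cc A(U',Y)$. Here $U'$ runs over the Nisnevich neighbourhoods of $u$, and $Y$ over those of $z$ in $\bb A^n\times U'$.

\begin{lem}\label{stalk}
If $\cc A$ is quasi-finite, the stalk of $\pi_!\cc A$ at $u$ is the weak product $\prod'_z\cc A_z$, that is, the union of the finite subproducts.
\end{lem}

\begin{proof}
Pass to the limit $S=\spec\cc O^h_{U,u}$. A closed subset of $\bb A^n_S$ finite over $S$ is a finite disjoint union of henselian local schemes $Z_z$. By Nisnevich excision, a section vanishing outside it is the same as a family of germs in the $\cc A_z$ vanishing outside the $Z_z$.

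Conversely, any germ in $\cc A_z$ vanishes outside a closed subset $D$, quasi-finite over $S$, of a neighbourhood of $z$. Since $S$ is henselian, we may shrink the neighbourhood so that $D$ is empty, or local and finite over $S$. We take for $Z_z$ the image of $D$.
\end{proof}

Thus, up to local equivalence, $\pi_!$ preserves stalkwise equivalences, filtered colimits, finite products and homotopy fibre sequences. It also preserves connectivity.

Put $S^j=(S^1)^{\wedge j}$. A map $f$ of quasi-finite presheaves is a \emph{$\pi_!$-equivalence} if $\pi_!(f\wedge S^j)$ is a motivic equivalence for all $j\geq0$.

\begin{lem}\label{equiv}
$(1)$ Stalkwise equivalences and $\bb A^1$-homotopy equivalences of quasi-finite presheaves are $\pi_!$-equivalences. So is the diagonal of a degreewise $\pi_!$-equivalence.

$(2)$ Let $\cc A$ be quasi-finite. Then $\cc A\wedge h$ is a $\pi_!$-equivalence if $\Sing h$ is a stalkwise equivalence, and also if $h$ is a motivic equivalence of spaces.
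\end{lem}

\begin{proof}
(1). The first case follows from Lemma~\ref{stalk}. A homotopy $\cc A\to\cc B^{\bb A^1}$ induces a homotopy $\pi_!\cc A\to(\pi_!\cc B)^{\bb A^1}$, which gives the second. The functor $\pi_!$ commutes with diagonals, which gives the third.

(2). For every $\cc H$, the map $\cc A\wedge\cc H\to\cc A\wedge\cc H^{\Delta^m}$ is an $\bb A^1$-homotopy equivalence of quasi-finite presheaves. By (1), $\cc A\wedge\cc H\to\cc A\wedge\Sing\cc H$ is a $\pi_!$-equivalence. This proves the first case. The second follows from the description of $L$ as a sequential colimit.
\end{proof}

\begin{defs}
A \emph{pair} $(\cc A,A)$ consists of a quasi-finite presheaf $\cc A$, a space $A$ and a map $\cc A\to A$ on $\cc C$.

An element of $\pi_!\cc A(U)$ gives a section of $A_{\mathrm{nis}}$ over $\bb A^n\times U$. This section extends by the base point to $(\bb P^1)^n\times U$. We obtain the \emph{scanning map}
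$$\pi_!\cc A\to\uHom(\bb P^{\wedge n},A_{\mathrm{nis}})\to\Om^nA.$$
The \emph{defect} of the pair is the object
$$\rho(\cc A,A)=\hofib\bigl(\{L\pi_!(\cc A\wedge S^j)\}_j\to\{\Om^n(A\wedge S^j)\}_j\bigr)$$
of the category $SH_{S^1}(k)$ of motivic $S^1$-spectra.
\end{defs}

The spectrum $\{\pi_!(\cc A\wedge S^j)\}_j$ has stalks $\bigvee_z\Sigma^\infty\cc A_z$, and $\bb P^{\wedge n}$ is compact. Hence $\rho$ preserves homotopy colimits of pairs. It inverts every map of pairs which is a $\pi_!$-equivalence on the first member and a motivic equivalence on the second.

A pointed Nisnevich sheaf $F$ on $Sm/k$ \emph{has supports} if for every $s\in F(Y)$ there is a closed subset $|s|\subset Y$ with the following property: for every $f\colon Y'\to Y$, we have $f^*s=*$ exactly when $f^{-1}|s|=\emptyset$. Pointed maps can only shrink supports. Put
$$F^{\qf}(U,Y)=\{s\in F(Y):\ |s|\text{ is quasi-finite over }U\},\qquad\rho(F)=\rho(F^{\qf},F).$$
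A closed subset of $(\bb P^1)^n\times U$ contained in $\bb A^n\times U$ is finite over $U$. Therefore
\begin{equation}\label{naive}
\pi_!F^{\qf}=\uHom(\bb P^{\wedge n},F).
\end{equation}

\begin{lem}\label{cech}
The functor $\rho$ inverts $\bb A^1$-homotopy equivalences of sheaves with supports. If $F'\to F$ is an epimorphism which preserves supports and $F'_\bullet$ is its \v Cech nerve, then $\rho(F)\simeq\hocolim\rho(F'_\bullet)$.
\end{lem}

\begin{proof}
A pointed homotopy takes $s$ to a section with support in $|s|\times\bb A^1$, so it restricts to the quasi-finite parts. In the second statement, $(F'_\bullet)^{\qf}$ is the \v Cech nerve of the stalkwise surjection $F'^{\qf}\to F^{\qf}$.
\end{proof}

The basic example is the sheaf $B/(B-B_0)$, where $B\in Sm/k$ and $B_0\subset B$ is closed. By Voevodsky's lemma~\cite[\S3]{GP}, a section over $Y$ is a closed subset $D\subset Y$ together with the germ of a map $f$ from an \'etale neighbourhood of $D$ to $B$, such that $f^{-1}(B_0)=D$. Its support is $D$.

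\begin{defs}
For a space $X$ and $c\geq n$ we set
$$Fr_n(X)=\pi_!\bigl((T^n)^{\qf}\wedge X\bigr),\qquad\rho_c(X)=\rho\bigl((T^c)^{\qf}\wedge X,\ T^c\wedge X\bigr).$$
\end{defs}

By~\eqref{naive}, $Fr_n(W_+)=\uHom(\bb P^{\wedge n},T^n\wedge W_+)$ is Voevodsky's sheaf $Fr_n(-,W)$. By Lemma~\ref{equiv}, both $Fr_n$ and $\rho_c$ preserve motivic equivalences. The functor $\rho_c$ also preserves homotopy colimits.

\section{Moving lemmas}

In this section we reduce the defect of a closed subset of a smooth scheme to the defects $\rho_c(W_+)$.

\begin{lem}\label{power}
Let $Y'\to\bb A^n\times S$ be a quasi-finite morphism of $k$-schemes of finite type, and let $a_1,\dots,a_n\in\cc O(Y')$. For $N\gg0$ the locus $\{x_1^N=a_1,\dots,x_n^N=a_n\}$ is quasi-finite over $S$.
\end{lem}

\begin{proof}
We may assume that $S$ is affine. Let $y\in Y'$. The element $a_i(y)$ is algebraic over the residue field of the image of $y$ in $\bb A^n\times S$. So it is a root of a polynomial with coefficients in $\cc O(S)[x]$ which do not all vanish at $y$. The same polynomial serves on a dense open subset of $\overline{\{y\}}$. By noetherian induction, finitely many polynomials serve for all $y$ and $i$. Let $C$ bound the degrees in $x$ of their coefficients.

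Suppose that a geometric fibre of our locus contains a curve. On its smooth projective model, let $\Delta$ be the smallest effective divisor bounding the poles of all the $x_i$. By quasi-finiteness, $\deg\Delta>0$.

On this curve $a_i$ is a root of a nonzero polynomial whose coefficients have poles bounded by $C\Delta$. Let $f$ be the leading coefficient. At every place $v$ we have
$$\max(0,-v(a_i))\leq v(f)+C\Delta_v.$$
Summing over $v$ gives $\deg a_i\leq C\deg\Delta$. Some $x_i$ has degree at least $(\deg\Delta)/n$. Since $x_i^N=a_i$, we get $N\leq nC$.
\end{proof}

Below $t=t_0\cdots t_m$ is the equation of the boundary of $\Delta^m$. Recall that for a $k$-vector space $V$, compatible $V$-valued polynomials on the faces of $\Delta^m$ extend to $\Delta^m$.

\begin{lem}\label{move1}
The inclusion $(T^n)^{\qf}\to T^n$ is stalkwise isomorphic to a map $h$ such that $\Sing h$ is a sectionwise equivalence.
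\end{lem}

\begin{proof}
Let $\cc O^{\qf}(U,Y)$ be the set of maps $\phi\colon Y\to\bb A^n$ whose zero locus is quasi-finite over $U$. Let $h$ be the map of presheaf quotients
$$\cc O^{\qf}/(\bb A^n-0)\to\bb A^n/(\bb A^n-0).$$
It is enough to show that $\Sing\cc O^{\qf}(U,Y)$ is a contractible Kan complex.

Given compatible sections on the faces of $\Delta^m$, extend them to a map $\wt\phi\colon Y\times\Delta^m\to\bb A^n$, and put $\phi_i=\wt\phi_i+tx_i^N$. Over $t=0$ the zero locus of $\phi$ is quasi-finite by assumption. Over $t\neq0$ it is quasi-finite for $N\gg0$, by Lemma~\ref{power} with $a_i=-\wt\phi_i/t$.
\end{proof}

The homotopies in Lemma~\ref{move1} move supports, so we shall use it only through Lemma~\ref{equiv}(2). The homotopies in the next lemma keep supports fixed.

Let $B_1\subset B_0$ be closed subsets of $B\in Sm/k$. Denote by
$$\cc S(B,B_0,B_1)\subset(B/(B-B_1))^{\qf}$$
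the subpresheaf of germs $(D,f)$ such that $f^{-1}(B_0)$ is quasi-finite over $U$ at the points of $D$. This condition can be checked on the geometric fibres over $U$. It then holds on a neighbourhood of $D$, because the quasi-finite locus is open.

Write $\rho(B,B_0,B_1)$ for the defect of the pair $(\cc S(B,B_0,B_1),B/(B-B_1))$. It does not change when $B$ is replaced by an \'etale neighbourhood of $B_1$.

\begin{lem}\label{move2}
Let $c\geq n$, and let $B\to\bb A^c\times W$ be an \'etale neighbourhood of $B_1=0\times W$. Suppose that the image of $B_0$ lies in a closed subset $\Sigma$ which is finite over $\bb A^{c-n}\times W$ under the projection forgetting the first $n$ coordinates. Then the inclusion
$$\cc S(B,B_0,B_1)\to(T^c\wedge W_+)^{\qf}$$
is a $\pi_!$-equivalence.
\end{lem}

\begin{proof}
A section of the target is a germ $(D,\phi,g)$, where $\phi=(\phi_1,\dots,\phi_c)$ and $g$ is a map to $W$. Let $I$ be the ideal generated by the $\phi_j$. If $\psi$ has entries in $I^2$, then $\phi+\psi$ generates $I$ near $D$, by Nakayama's lemma.

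Let $\cc A_m(U,Y)$ be the set of germs $(D,\phi,g,\psi)$, where $(D,\phi,g)$ is as above, $\psi\in(I^2)^{\oplus c}\otimes k[\Delta^m]$, and
$$(D\times\Delta^m,\phi+\psi,g)\in\cc S(B,B_0,B_1)(U\times\Delta^m,Y\times\Delta^m).$$
These presheaves are quasi-finite. Our inclusion factors as
$$\cc S(B,B_0,B_1)\xrightarrow{\psi=0}\cc A_0\to\cc A_\bullet\to(T^c\wedge W_+)^{\qf}.$$
The first map is an $\bb A^1$-homotopy equivalence, by the homotopy $(\phi+s\psi,(1-s)\psi)$. Each map $\cc A_0\to\cc A_m$ is one as well, by a contraction of $\Delta^m$. By Lemma~\ref{equiv}(1), it remains to show that the last map is a trivial fibration on stalks.

We may assume that $\phi$, $g$ and compatible $\psi$'s on the faces of $\Delta^m$ are defined on an affine $Y$. Extend the $\psi$'s to some $\wt\psi\in(I^2)^{\oplus c}\otimes k[\Delta^m]$. Put
$$\psi_i=\wt\psi_i+t\sum_{j=1}^c\phi_j^2x_i^{jN}\quad(i\leq n),\qquad\psi_i=\wt\psi_i\quad(i>n).$$
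Over $t=0$ the required condition holds by assumption.

To treat $t\neq0$, let $Y'$ be the scheme over $(Y-D)\times\{t\neq0\}$ of those $(w,a)\in\bb A^n\times\bb A^n$ for which
$$\bigl(w,(\phi_i+\wt\psi_i)_{i>n},g\bigr)\in\Sigma,\qquad w_i=\phi_i+\wt\psi_i+t\sum_{j=1}^c\phi_j^2a_i^j\quad(i\leq n).$$
Over each point there are finitely many $w$, by the hypothesis on $\Sigma$. For each $w$ there are finitely many $a$, because some $\phi_j$ is nonzero. So Lemma~\ref{power} applies to $Y'$.

Over $t\neq0$, the preimage of $\Sigma$ under $(\phi+\psi,g)$ lies in the union of $D\times\Delta^m$ and the image of $\{x_i^N=a_i\}\subset Y'$. Hence it is quasi-finite over $U\times\Delta^m$ for $N\gg0$. Thus $\psi$ is the required filler.
\end{proof}

Take $B=\bb A^{c+j}\times W$ and $B_0=0\times\bb A^j\times W$. We obtain the following.

\begin{cor}\label{shift}
For $c\geq n$ and $j\geq0$, the map $(T^c)^{\qf}\wedge T^j\wedge W_+\to(T^{c+j}\wedge W_+)^{\qf}$ is a $\pi_!$-equivalence. In particular,
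$$\rho_{c+j}(W_+)\simeq\rho_c(T^j\wedge W_+),$$
and this is a direct summand of $\Sigma^j\rho_c((\bb G_m^j\times W)_+)$.
\end{cor}

\begin{defs}
For $c\geq n$, let $\cc R_c$ be the smallest class of objects of $SH_{S^1}(k)$ which is closed under homotopy colimits and extensions and contains $\rho_{c'}(W_+)$ for all $c'\geq c$ and $W\in Sm/k$.
\end{defs}

This class is closed under retracts, since a retract is a sequential homotopy colimit.

\begin{prop}\label{cells}
If $\codim B_0\geq n$ and $\codim B_1\geq c\geq n$, then $\rho(B,B_0,B_1)\in\cc R_c$.
\end{prop}

\begin{proof}
For a closed subset $B_2\subset B_1$, inspection of stalks gives a cofibre sequence
$$\rho(B-B_2,B_0-B_2,B_1-B_2)\to\rho(B,B_0,B_1)\to\rho(B,B_0,B_2).$$
By noetherian induction we may therefore remove proper closed subsets from $B_1$. Since $k$ is perfect, we may assume that $W=B_1$ is smooth and irreducible, of codimension $c'\geq c$.

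Zariski locally on $W$, the embeddings $W\subset B$ and $W\subset\bb A^{c'}\times W$ have a common \'etale neighbourhood~\cite[\S3.2]{MV}. So we may assume that $B$ is a connected \'etale neighbourhood of $0\times W$ in $\bb A^{c'}\times W$.

Let $\Sigma$ be the closure of the image of $B_0$. Its generic fibre over $W$ has dimension at most $c'-n$. Since $k$ is infinite, after a $k$-linear change of coordinates and a shrinking of $W$ the set $\Sigma$ is finite over $\bb A^{c'-n}\times W$. Lemma~\ref{move2} now gives $\rho(B,B_0,B_1)\simeq\rho_{c'}(W_+)$.
\end{proof}

\section{Framed motives of level $n$}

In this section we prove that all the defects $\rho_c(X)$ vanish. We use the following result from the theory of framed motives. For $e=0$ it is contained in~\cite[Theorems~4.1 and~10.7]{GP}, completed in characteristic $2$ by~\cite{DP}. The case $e>0$ reduces to the corresponding statement for simplicial schemes by~\cite[Theorem~1.1]{GNP}.

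\begin{thm}[Garkusha--Panin, Garkusha--Neshitov--Panin]\label{gp}
For $W\in Sm/k$, $e\geq0$ and $j\geq1$, the canonical map
$$\colim_m\uHom(\bb P^{\wedge m},T^{e+m}\wedge W_+\wedge S^j)\to\colim_m\Om^m(T^{e+m}\wedge W_+\wedge S^j)$$
is a motivic equivalence.
\end{thm}

Fix $c\geq n$ and $m\geq1$, and consider the sheaf
$$F=F_m(W)=\uHom(\bb P^{\wedge m},T^{c+m}\wedge W_+).$$
A section over $Y$ is a germ $(D,\theta,g)$. Here $D\subset\bb A^m\times Y$ is finite over $Y$, the map $(\theta,g)$ takes an \'etale neighbourhood of $D$ to $\bb A^{c+m}\times W$, and $\theta^{-1}(0)=D$. We give $D$ the scheme structure defined by $\theta$. In this section $x$ denotes the coordinate on $\bb A^m$.

The sheaf $F$ has supports: the support of $s=(D,\theta,g)$ is the image of $D$ in $Y$. Let $|s|_1\subset|s|$ be the closed subset over which the fibres of $D$ have degree at least $2$. Let $J\subset F$ be the subsheaf defined by $|s|_1=\emptyset$; this means that $D\to Y$ is a closed immersion. The canonical map $T^c\wedge W_+\to F$ is given by $\theta=(\phi,x)$, and it factors through $J$.

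\begin{prop}\label{transv}
The cofibre of $\rho(J)\to\rho(F)$ belongs to $\cc R_{2c}$.
\end{prop}

\begin{proof}
Let $\Aff$ be the affine space of affine-linear maps $\bb A^m\to\bb A^{c+m}$. Suppose that $S,B\in Sm/k$ and that $B\to\Aff\times S$ is \'etale. Let $a\colon B\to\Aff$ be the projection. Call $(D,\theta,g)\in F(B)$ \emph{horizontal} if it can be defined on a neighbourhood $V$ of $D$ with the following property: there are an \'etale $\bb A^m\times S$-scheme $V_0$ and a map $V\to V_0$ over $\bb A^m\times S$ such that $\theta-a(x)$ and $g$ are pulled back from $V_0$.

\emph{Step 1. A horizontal section $s$ satisfies $\codim|s|\geq c$ and $\codim|s|_1\geq2c$.}

The map $V\to V_0\times\Aff$ is \'etale. At a given point of $V_0$, the value and the Jacobian $\partial\theta/\partial x$ of $\theta$ form a system of affine coordinates on $\Aff$. Hence $\dim D\leq\dim B-c$.

The non-injective $(c+m)\times m$ matrices have codimension $c+1$. So the ramification locus of $D\to B$ has dimension at most $\dim B-2c-1$.

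The map $V\times_BV\to(V_0\times_SV_0)\times\Aff$ is also \'etale, and the values of $a$ at two distinct points of $\bb A^m$ are independent. So the complement of the diagonal in $D\times_BD$ has dimension at most $\dim B-2c$. The set $|s|_1$ is the union of the images of the last two loci.

\emph{Step 2.} Let $\cc I$ be the category of triples $(S,B,s)$ with $s$ horizontal. A morphism consists of compatible maps $S'\to S$ and $B'\to B$, the latter over $\Aff$, which pull $s$ back to $s'$. We claim that
\begin{equation}\label{pres}
\hocolim_{\cc I}B(Y)\to F(Y)\times\Aff(Y)
\end{equation}
is a weak equivalence for every henselian local scheme $Y$ of a smooth variety.

Fix $a_0\in\Aff(Y)$. Consider the category of pairs $(S,B)$ equipped with a map $Y\to B$ over $a_0$. It has finite products. Two parallel arrows are equalized by replacing $S$ with a smooth model of $Y$, pulling back $B$, and passing to an open subset. So this category is cofiltered. A coinitial system is given by the smooth models of $Y$ together with the \'etale neighbourhoods of the graph of $a_0$.

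Let $H$ be the henselization of $\Aff\times Y$ at the closed point of this graph. It follows that the part of the source of~\eqref{pres} over $a_0$ is equivalent to the set of horizontal sections over $H$. We must show that restriction to the graph is a bijection from this set to $F(Y)$.

A section over $H$ is determined by its germs at the points of the closed fibre. If it is horizontal, the germs of $\theta-a(x)$ and $g$ are pulled back from $\bb A^m\times Y$. They are therefore determined by their restrictions to the graph. This proves injectivity.

Given $(D,\theta,g)\in F(Y)$, consider $\theta-a_0(x)+a(x)$ over $H$. The closed fibre of its zero scheme is that of $D$. Since $H$ is henselian, this zero scheme has an open and closed part which is finite over $H$ and has the same closed fibre. By Nakayama's lemma this part embeds in $\bb A^m\times H$. It defines a horizontal extension of the given section. This proves the claim.

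\emph{Step 3.} The target of~\eqref{pres} is discrete, so~\eqref{pres} remains an equivalence over any subset of $F(Y)$. We use the subsets $F-J$ and $F^{\qf}-J^{\qf}$ of the stalks. They show that the pair $(F^{\qf}/J^{\qf},F/J)\wedge\Aff_+$ is stalkwise equivalent to the homotopy colimit over $\cc I$ of the pairs
$$\bigl(\cc S(B,|s|,|s|_1),\ B/(B-|s|_1)\bigr).$$
The factor $\Aff_+$ does not change the defect, by Lemma~\ref{equiv}(2). Step~1 and Proposition~\ref{cells} complete the proof.
\end{proof}

\begin{lem}\label{gl}
The cofibre of $GL_j\to GL_{j+1}$ is motivically equivalent to the cofibre of a map $T^j\wedge W'_+\to T^j\wedge W''_+$, with $W',W''\in Sm/k$.
\end{lem}

\begin{proof}
Write the last column of a matrix as $(v,\lambda)\in\bb A^j\times\bb A^1$. Put $M=\{\lambda=1\}$ and $O=\{v\neq0\}$. Then $M\cong GL_j\times\bb A^{2j}$.

Where $v_i\neq0$, adding multiples of the $i$th row to the last row identifies $O$ with $(M\cap O)\times\bb A^1$, and this does not change $v$. By Zariski descent, $M\cap O\to O$ is a motivic equivalence. So our cofibre is that of $M/(M\cap O)\to GL_{j+1}/O$. By homotopy purity~\cite{MV}, both terms are Thom spaces of trivial bundles of rank $j$.
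\end{proof}

\begin{prop}\label{imm}
The cofibre of $\rho_c(W_+)\to\rho(J)$ belongs to $\cc R_{2c}$.
\end{prop}

\begin{proof}
Let $\Aff'\subset\Aff$ be the open subset of injective maps, and let $\Aff''\subset\Aff'$ be the open subset of those without a zero. Put $J_0=(\Aff'/\Aff'')\wedge W_+$. There are support-preserving maps
$$T^c\wedge W_+\to J_0\to J.$$

We first show that $\rho(J_0)\simeq\rho(J)$. For a section of $J(Y)$, regard $D$ as a closed subscheme of $Y$. Let $\wt J$ be the sheaf of sections of $J$ equipped with the germ, along $D\subset Y$, of a map $\xi$ to $\bb A^m$ which extends $x|_D$. Put $\wt J_0=J_0\times_J\wt J$.

The map $\wt J\to J$ is an epimorphism. Linear interpolation between the choices of $\xi$ shows that each term of its \v Cech nerve contains $\wt J$ as an $\bb A^1$-deformation retract. By Lemma~\ref{cech}, $\rho(\wt J)\simeq\rho(J)$. In the same way $\rho(\wt J_0)\simeq\rho(J_0)$.

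For a section of $\wt J$, put
$$\theta_s(x)=\theta(\xi)+\frac{\theta(\xi+s(x-\xi))-\theta(\xi)}{s},\qquad g_s(x)=g(\xi+s(x-\xi)).$$
These are germs along $D\times\bb A^1$. We have $\theta_s\equiv\theta$ modulo $(x-\xi)^2$, and the entries of $x-\xi$ lie in the ideal of $D$. By Nakayama's lemma, $\theta_s$ cuts out $D\times\bb A^1$.

At $s=0$ the map $\theta_s$ is affine-linear in $x$, and it is injective near $D$ because $D\to Y$ is unramified. Also $g_0$ does not depend on $x$. The homotopy is constant on $\wt J_0$. Hence $\wt J_0\to\wt J$ is an $\bb A^1$-homotopy equivalence, and $\rho(J_0)\simeq\rho(J)$.

It remains to compare $T^c\wedge W_+$ with $J_0$. Let $\iota\colon\bb A^m\to\bb A^{c+m}$ be the inclusion of the last $m$ coordinates. Let $H\subset GL_{c+m}$ be the subgroup fixing $\iota$. The map
$$GL_{c+m}\times\bb A^{c+m}\to\Aff',\qquad(\gamma,v)\mapsto\gamma(\iota x+v),$$
is a Zariski locally trivial $H$-torsor. The image of $(\gamma,v)$ has a zero exactly when $v\in\iota(\bb A^m)$. By Lemma~\ref{cech},
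$$\rho(J_0)\simeq\hocolim\rho_c\bigl((GL_{c+m}\times H^\bullet\times\bb A^m\times W)_+\bigr).$$
The same formula with $H$ in place of $GL_{c+m}$ gives $\rho_c((\bb A^m\times W)_+)\simeq\rho_c(W_+)$.

Hence the cofibre of $\rho_c(W_+)\to\rho(J_0)$ is a homotopy colimit of objects $\rho_c(K\wedge W'_+)$, where $K$ is the cofibre of $H\to GL_{c+m}$. The inclusion $GL_c\to H$ is a motivic equivalence. Apply Lemma~\ref{gl} for $c\leq j<c+m$, and then Corollary~\ref{shift}. We find that these objects lie in $\cc R_{2c}$.
\end{proof}

The main result of the section computes the framed motive of level $n$.

\begin{thm}\label{stable}
For every space $X$ we have $\rho_n(X)=0$. In other words, the scanning map
$$\bigl(Fr_n(X),Fr_n(X\wedge S^1),Fr_n(X\wedge S^2),\dots\bigr)\to\Om^n\Si^n\Sigma^\infty_{S^1}X$$
is an isomorphism in $SH_{S^1}(k)$.
\end{thm}

\begin{proof}
We first show that
\begin{equation}\label{key}
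\Sigma\rho_c(W_+)\in\cc R_{2c}\qquad\text{for all }c\geq n\text{ and }W\in Sm/k.
\end{equation}
By Propositions~\ref{transv} and~\ref{imm}, the cofibre $C_m(W)$ of $\rho_c(W_+)\to\rho(F_m(W))$ lies in $\cc R_{2c}$. It is functorial in pointed maps of $W_+$. Put
$$F_{m,j}=\uHom(\bb P^{\wedge m},T^{c+m}\wedge W_+\wedge S^j).$$
The cofibre of $\Sigma^j\rho_c(W_+)\to\rho(F_{m,j})$ is the realization of the $j$-fold simplicial object
$$(s_1,\dots,s_j)\mapsto C_m(W^{\sqcup s_1\cdots s_j}),$$
which vanishes when some $s_i$ is zero.

If $N_\bullet$ is a simplicial object of $\cc R_{2c}$ with $N_0=0$, then $\Sigma^{-1}|N_\bullet|\in\cc R_{2c}$. Indeed, the skeletal quotients of $|N_\bullet|$ are retracts of $\Sigma^sN_s$ with $s\geq1$. Applying this $j$ times, we see that the cofibre of $\rho_c(W_+)\to\Sigma^{-j}\rho(F_{m,j})$ lies in $\cc R_{2c}$. Thus~\eqref{key} will follow once we know that
$$\hocolim_{m,j}\Sigma^{-j}\rho(F_{m,j})=0.$$

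Put $F_{\infty,j}=\colim_mF_{m,j}$. Every $S^1$-spectrum $\{A_j\}$ is the homotopy colimit of the $\Sigma^{-j}\Sigma^\infty A_j$. By Lemma~\ref{stalk} and~\eqref{naive}, the homotopy colimit above is therefore the fibre of the map of spectra
$$\{L\uHom(\bb P^{\wedge n},F_{\infty,j})\}_j\to\{\Om^nF_{\infty,j}\}_j.$$
For $j\geq1$ consider the maps
$$\uHom(\bb P^{\wedge n},F_{\infty,j})\to\Om^nF_{\infty,j}\to\colim_m\Om^{n+m}(T^{c+m}\wedge W_+\wedge S^j).$$
The second is an equivalence by Theorem~\ref{gp} with $e=c$. The composite is a motivic equivalence by Theorem~\ref{gp} with $e=c-n$. Hence so is the first, and~\eqref{key} is proved.

Now take $c=\max(n,2)$. By (M2), all the $\rho_c(W_+)$ are $(-1)$-connective. Suppose that they are all $r$-connective. By Corollary~\ref{shift}, every object of $\cc R_{2c}$ is then $(r+c)$-connective. By~\eqref{key}, every $\rho_c(W_+)$ is $(r+c-1)$-connective, and $r+c-1>r$. By induction all homotopy sheaves of $\rho_c(W_+)$ vanish. So $\rho_c(W_+)=0$, and $\cc R_c=0$ by Corollary~\ref{shift}.

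If $n=1$, then~\eqref{key} gives $\Sigma\rho_1(W_+)\in\cc R_2=0$. Thus $\rho_n(W_+)=0$ in all cases. Every space is a homotopy colimit of spaces of the form $W_+$, so $\rho_n=0$.
\end{proof}

\section{The approximation theorem}

In this section we pass from $S^1$-spectra to spaces. We write $T=T^n$ and
$$E(X)=LFr_n(X),\qquad E'(X)=\Om^n(T\wedge X).$$
Let $\alpha_X\colon E(X)\to E'(X)$ be the scanning map, and let $R(X)$ be its homotopy fibre. If $X$ is $c$-connective, then so are $E(X)$ and $E'(X)$, by Lemma~\ref{stalk} and (M2).

We begin with two general facts.

\begin{lem}\label{conn}
If $f\colon X\to Y$ is an $m$-connected map of connected spaces and $m\geq2$, then $Lf$ is $m$-connected.
\end{lem}

\begin{proof}
Take the Moore--Postnikov factorization $LX\to Z\to LY$ in which the first map is $m$-connected and the second has $(m-1)$-truncated fibres. The sheaf $\pi_iZ$ is $\pi_iLX$ for $i<m$, the image of $\pi_mLf$ for $i=m$, and $\pi_iLY$ for $i>m$. By (M1), $Z$ is local.

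Since $f$ is $m$-connected, $Y\to LY$ lifts to $Z$ under $X$. The lift extends to a section of $Z\to LY$ under $LX$. Hence $\pi_iLf$ is surjective for $i\leq m$ and injective for $i<m$.
\end{proof}

\begin{lem}\label{real}
Let $Z_\bullet$ be a simplicial object in connected local spaces with abelian $\pi_1$. Then $|Z_\bullet|$ is local. If all the $Z_s$ are $(n+1)$-connective, then $|\Om^nZ_\bullet|\simeq\Om^n|Z_\bullet|$.
\end{lem}

\begin{proof}
The first claim follows from (M1) and the spectral sequence $\pi_s\pi_t(Z_\bullet)\Rightarrow\pi_{s+t}|Z_\bullet|$.

For the second, suppose first that $Z_\bullet=K(M_\bullet,t)$ with $t>n$. On $S^1$-spectra, $\Om^n$ commutes with homotopy colimits and with $\Omega^\infty$. Moreover $\Omega^\infty$ commutes with realizations of connective spectra. By (M2), this proves the claim in that case.

Realization preserves fibre sequences with connected bases. So (M2) and induction give the claim for each Postnikov truncation of $Z_\bullet$. By (M2) again, passing to a high truncation changes neither side in a given range of degrees.
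\end{proof}

The next lemma says that the cross effect of the scanning map is again a scanning map.

\begin{lem}\label{cross}
Let $X_1$ and $X_2$ be $c$-connective, $c\geq1$. Consider the map of homotopy fibre sequences
$$\begin{CD}
N@>>>Fr_n(X_1\vee X_2)@>>>Fr_n(X_1)\times Fr_n(X_2)\\
@VVV@VVV@VVV\\
N'@>>>E'(X_1\vee X_2)@>>>E'(X_1)\times E'(X_2).
\end{CD}$$
Then $LN\to N'$ is equivalent to $\alpha_{X_3}$ for some $(c+1)$-connective space $X_3$.
\end{lem}

\begin{proof}
For a reduced simplicial set $K$, let $GK$ be its Kan loop group. Let $PK\to K$ be the universal $GK$-bundle, and put $QK=PK/GK$, the space obtained by collapsing the fibre. Thus $QK\simeq\Sigma\Omega K$.

The homotopy fibre of $K_1\vee K_2\to K_1\times K_2$ is $PK_1\times GK_2\cup GK_1\times PK_2$. Collapsing the contractible subspace $PK_1\times*\cup GK_1\times PK_2$ gives a natural weak equivalence from it to $QK_1\wedge GK_2$. A simplex of any of these spaces involves only finitely many simplices of the $K_i$. So these constructions, applied sectionwise, preserve quasi-finite presheaves.

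We may assume that the $X_i$ are reduced. Put $\cc A_i=T^{\qf}\wedge X_i$ and $A_i=T\wedge X_i$.

The functors $G(-\wedge X_i)$ and $Q(-\wedge X_i)$ preserve stalkwise equivalences, $\bb A^1$-homotopies, filtered colimits and, up to weak equivalence, realizations. Hence they preserve motivic equivalences of spaces. For the same reason, the proof of Lemma~\ref{equiv}(2) applies to $\cc A\wedge G(-\wedge X_i)$ and $\cc A\wedge Q(-\wedge X_i)$ for every quasi-finite $\cc A$. By Lemma~\ref{move1}, the maps
\begin{equation}\label{swap}
\cc A\wedge T^{\qf}\to\cc A\wedge T,\qquad\cc A\wedge G\cc A_i\to\cc A\wedge GA_i,\qquad\cc A\wedge Q\cc A_i\to\cc A\wedge QA_i
\end{equation}
are $\pi_!$-equivalences.

Put $B_i=S^{n-1}\wedge\bb G_m^{\wedge n}\wedge X_i$. Then $GA_i$ is motivically equivalent to the connected space $\Omega\Sigma B_i$. By (M4) we get $N'\simeq\Om^n(QA_1\wedge GA_2)$. By Lemma~\ref{stalk} and naturality, $N\to N'$ is the scanning map of the pair
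$$(Q\cc A_1\wedge G\cc A_2,\ QA_1\wedge GA_2).$$

By the James splitting (see~\cite{WW} for presheaves), $QA_1$ is motivically equivalent to $\bigvee_{d\geq1}\Sigma B_1^{\wedge d}$. So it is motivically equivalent to $T\wedge X_4$, where $X_4=X_1\wedge\bigvee_{d\geq0}B_1^{\wedge d}$ is $c$-connective. By~\eqref{swap} and Lemma~\ref{equiv}(2) there is a chain of $\pi_!$-equivalences
\begin{multline*}
Q\cc A_1\wedge G\cc A_2\to QA_1\wedge G\cc A_2\simeq T\wedge X_4\wedge G\cc A_2\\
\leftarrow T^{\qf}\wedge X_4\wedge G\cc A_2\to T^{\qf}\wedge X_4\wedge GA_2.
\end{multline*}
At each step one quasi-finite factor stays fixed. The chain lies over the motivic equivalence $QA_1\wedge GA_2\simeq T\wedge X_4\wedge GA_2$. Hence we may take $X_3=X_4\wedge LGA_2$.
\end{proof}

We do not know in advance that $L$ preserves the upper fibre sequence of Lemma~\ref{cross}, since its base need not be simply connected. We therefore localize fibrewise.

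\begin{lem}\label{add}
$(1)$ On connected spaces, the functors $\pi_1E$ and $\pi_1E'$ take finite wedges to products and have abelian values.

$(2)$ Let $c\geq1$ and $m\geq0$. Suppose that $R(X)$ is $(m+1)$-connective for all $(c+1)$-connective $X$. Then, on $c$-connective spaces, $\pi_mR$ takes finite wedges to products.
\end{lem}

\begin{proof}
We use the notation of Lemma~\ref{cross}. Let $B$ and $B'$ be the bases of the two rows, and put $\Gamma=\Omega B$. By (M3), $\Gamma$ acts on $LN$, and
$$Fr_n(X_1\vee X_2)\simeq N_{h\Gamma}\to(LN)_{h\Gamma}$$
is a motivic equivalence.

(1). Both $LN$ and $N'$ are simply connected. So the maps $(LN)_{h\Gamma}\to B$ and $E'(X_1\vee X_2)\to B'$ are $2$-connected. By Lemma~\ref{conn}, so is $E(X_1\vee X_2)\to LB$. This proves the first claim. The second follows from the Eckmann--Hilton argument applied to the fold map.

(2). If $m=0$, then $\pi_0R$ is the cokernel of $\pi_1E\to\pi_1E'$, and we use (1).

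Let $m\geq1$. The map $LN\to N'$ is $(m+1)$-connected by Lemma~\ref{cross}. Hence so is
$$(LN)_{h\Gamma}\to N'_{h\Gamma}\simeq B\times^h_{B'}E'(X_1\vee X_2).$$
By Lemma~\ref{conn} and (M3), the map
$$E(X_1\vee X_2)\to LB\times^h_{B'}E'(X_1\vee X_2)$$
is $(m+1)$-connected. Taking fibres over the base point of $E'(X_1\vee X_2)$, we find that $R(X_1\vee X_2)\to R(X_1)\times R(X_2)$ is $(m+1)$-connected.
\end{proof}

\begin{thm}[Approximation]\label{approx}
For every $\bb A^1$-connected space $X$ and every $n\geq1$, the scanning map $Fr_n(X)\to\Om^n\Si^nX$ is a motivic equivalence.
\end{thm}

\begin{proof}
Both sides preserve motivic equivalences, so we may assume that $X$ is connected. We prove the following statement by induction on $r\geq-1$:
\begin{center}
for all $c\geq1$ and all $c$-connective $X$, the space $R(X)$ is $(c+r)$-connective.
\end{center}
It holds for $r=-1$, because $E(X)$ and $E'(X)$ are $c$-connective. Assume it for $r$. Let $X$ be $c$-connective and put $m=c+r$. We must show that $\pi_mR(X)=0$.

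The space $X\wedge S^1$ is the realization of the simplicial space $s\mapsto X^{\vee s}$. By Lemmas~\ref{real} and~\ref{add}(1),
$$|E(X^{\vee\bullet})|\simeq E(X\wedge S^1),\qquad|E'(X^{\vee\bullet})|\simeq E'(X\wedge S^1).$$
The spaces $E'(X^{\vee s})$ are connected. Therefore $|R(X^{\vee\bullet})|\simeq R(X\wedge S^1)$.

Each $R(X^{\vee s})$ is $m$-connective, and $R(*)$ is contractible. By Lemma~\ref{add}(2), the simplicial sheaf $\pi_mR(X^{\vee\bullet})$ is the bar construction of the abelian group $\pi_mR(X)$. It follows that the inclusion of the $1$-skeleton, $R(X)\wedge S^1\to R(X\wedge S^1)$, induces an isomorphism
$$\pi_mR(X)\cong\pi_{m+1}R(X\wedge S^1).$$
The same argument applies to each $X\wedge S^j$. Hence
$$\pi_mR(X)\cong\colim_j\pi_{m+j}R(X\wedge S^j)=\pi_m\rho_n(X),$$
which vanishes by Theorem~\ref{stable}.

This completes the induction. So $R(X)$ is contractible, and since $E'(X)$ is connected, $\alpha_X$ is an equivalence.
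\end{proof}

\begin{cor}\label{spheres}
For $q>n\geq1$ and $W\in Sm/k$, the canonical map
$$\uHom(\bb P^{\wedge n},T^q\wedge W_+)\to\Om^n(T^q\wedge W_+)$$
is a motivic equivalence.
\end{cor}

\begin{proof}
By Corollary~\ref{shift} and~\eqref{naive}, the map from $Fr_n(T^{q-n}\wedge W_+)$ to the source is a motivic equivalence. The space $T^{q-n}\wedge W_+$ is $\bb A^1$-connected, so Theorem~\ref{approx} applies.
\end{proof}

\section{Reconstructing motivic spaces from their $\bb P^1$-loop spaces}

Let $\cc H(0)$ be the $\infty$-category of connected local spaces. It is generated under colimits by the spaces $S^1\wedge W_+$, $W\in Sm/k$. Let $\cc H(n)$ be the full subcategory of the $\infty$-category of local spaces generated under colimits by the spaces $S^1\wedge T^n\wedge W_+$.

\begin{thm}[Reconstruction]\label{recon}
The functor $LFr_n$ carries the structure of a monad on $\cc H(0)$, and $\Om^n$ induces an equivalence
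$$\cc H(n)\simeq\mathrm{Alg}_{LFr_n}(\cc H(0)).$$
\end{thm}

\begin{proof}
By (M2), the objects of $\cc H(n)$ are $(n+1)$-connective, and there is an adjunction
$$\Si^n:\cc H(0)\rightleftarrows\cc H(n):\Om^n.$$
The right adjoint is conservative, because the image of the left adjoint generates $\cc H(n)$ under colimits. It preserves geometric realizations by Lemma~\ref{real}. By the Barr--Beck--Lurie theorem~\cite[4.7.3.5]{Lur}, the adjunction is monadic. Theorem~\ref{approx} identifies the underlying functor of the monad with $LFr_n$.
\end{proof}

\begin{rem}
The model can be made scheme-theoretic. Suppose that $W$ is affine and \'etale over an affine space. By~\cite[2.2.20 and 5.1.5]{EHKSY}, $Fr_n(-,W)$ is motivically equivalent to a disjoint union $\mathrm{Hilb}^{fr}(\bb A^n;W)$ of smooth schemes. This parametrizes finite local complete intersections in $\bb A^n$ with a trivialized conormal sheaf and a map to $W$. By Theorem~\ref{approx}, $\Om^n\Si^n(S^1\wedge W_+)$ is the motivic homotopy type of the smooth simplicial scheme
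$$s\mapsto\mathrm{Hilb}^{fr}(\bb A^n;W^{\sqcup s}).$$
\end{rem}

\section{Concluding remarks}

As in topology, the connectivity assumption in Theorem~\ref{approx} cannot be dropped. The sheaf $Fr_n(S^0)$ decomposes according to the degree of the support. Its part of degree $0$ is a point, and its part of degree $1$ is motivically equivalent to $GL_n$. So $LFr_n(S^0)$ is not a loop space.

For disconnected $X$ one expects the scanning map to be a group completion in a suitable sense. Theorem~\ref{stable} is the $S^1$-stable form of this expectation, but we do not prove an unstable form. Its formulation already needs care, because two correspondences of the same level can be added directly only when their supports are disjoint.

The monad structure in Theorem~\ref{recon} is transported from $\Om^n\Si^n$. It would be interesting to describe it by operations on the framed Hilbert schemes of $\bb A^n$, which would then play the part of the little discs operad.

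\end{document}
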